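# The complete continuity and Radon–Nikodým properties are determined by subspaces with a basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Banach space failing the complete continuity property has a subspace with a Schauder basis that fails it. The same holds for the Radon–Nikodým property. These results strengthen the finite-dimensional decomposition theorems of Girardi–Johnson and Bourgain, and answer the corresponding basis questions.

## 1. Introduction

Spaces are real, subspaces are closed, and $L_1=L_1([0,1),\mu)$ with Lebesgue measure. A space $X$ has the *complete continuity property* (CCP) if every operator $L_1\to X$ maps weakly convergent sequences to norm convergent ones. It has the *Radon–Nikodým property* (RNP) if every such operator is representable. Equivalently, every $L_1$-bounded $X$-valued martingale converges almost surely [C, DU].

### Previous results

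* Bourgain [B] proved that a space failing the RNP has a subspace with a finite-dimensional decomposition (FDD) failing the RNP.
* Wessel (see [GJ]) proved that a space failing the CCP has a subspace with a basis failing the RNP.
* Girardi and Johnson [GJ] proved that a space failing the CCP has a subspace with an FDD failing the CCP. They obtained a basis under additional local assumptions, such as failure of finite cotype.
* López-Pérez and Soler Arias [LS] proved that the weak-star point of continuity property is determined by subspaces with a basis, within duals of separable spaces.

Whether the CCP and the RNP are determined by subspaces with a basis is stated as open in [GJ]. The RNP question goes back to [B] and is recorded as open in [LS]. I know of no later solution of either question. One obstacle is that finite-dimensional subspaces cannot always be enlarged, inside the given space, to subspaces with uniformly bounded basis constants [Sz].

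### New results

A *dyadic splitting* of a set $A^0_1$ of positive measure is a family $(A^n_k)_{n\ge0,\,1\le k\le2^n}$ in which each $A^n_k$ is partitioned into two sets $A^{n+1}_{2k-1},A^{n+1}_{2k}$ of equal measure. Its Haar system is
$$h_1=\frac{1_{A^0_1}}{\mu(A^0_1)},\qquad h_{2^n+k}=\frac{1_{A^{n+1}_{2k-1}}-1_{A^{n+1}_{2k}}}{\mu(A^n_k)}.$$

**Theorem A.** *Let $T:L_1\to X$ be an operator that is not completely continuous, and let $\tau_n>1$ for $n\ge0$. There are $\delta>0$, a dyadic splitting with Haar system $(h_j)$, functionals $x_n^*\in S_{X^*}$, and finite-dimensional subspaces $G_{-1},G_0,G_1,\dots$ of $X$ such that, for $n\ge0$ and $1\le k\le2^n$:*

1. *$x_n^*(Th_{2^n+k})>\delta$;*
2. *$Th_1\in G_{-1}$ and $Th_{2^n+k}\in G_n$;*
3. *$G_n$ is annihilated by a finite subset of $S_{X^*}$ that norms $G_{-1}+\dots+G_{n-1}$ within $\tau_n$;*
4. *each of $G_{-1},G_0,\dots$ has a basis with constant at most $200$.*

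*Consequently, every space failing the CCP has a subspace that fails the CCP and has a basis with constant at most $402$.*

Conditions 1–3 give the main theorem of [GJ]. Condition 4 is new and needs no assumption on $X$.

**Theorem B.** *Every space failing the RNP has a subspace that fails the RNP and has a basis with constant at most $40$.*

The two proofs are independent, and the constants are not optimized.

Theorem A uses the splitting argument of [GJ], Brunel–Sucheston spreading models, Dvoretzky's theorem, and Pełczyński's idea of dividing an identity operator into many small pieces [P]. Its Haar multiplier estimate is modelled on the fact that indicators of half-lines multiply Sobolev spaces of small smoothness [St]. Theorem B combines random trees with Mazur's construction of basic sequences and an energy increment argument of the kind used in strong regularity lemmas [AFKS]. As in [B], the FDD projections send nodes of a tree to their ancestors.

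### Three standard facts

**(F)** Let $(G_n)$ be finite-dimensional subspaces, possibly zero. Suppose $\|y\|\le\tau_n\|y+z\|$ whenever $z\in G_n$ and $y$ lies in the sum of the preceding spaces, where $\tau_n\ge1$ and $\tau=\prod\tau_n<\infty$. Then $(G_n)$ is an FDD of its closed span, with constant at most $\tau$. If each $G_n$ has a basis with constant at most $K$, their concatenation is a basis with constant at most $\tau(1+2K)$.

**(M)** Let $0<\alpha<1/2$. If $f\in B_{X^*}$, $f(y)\ge(1-\alpha)\|y\|$ and $|f(z)|\le\alpha\|z\|$, then $\|y\|\le\frac{1+\alpha}{1-2\alpha}\|y+z\|$.

**(N)** If $\dim Y\le D$ and $0<\alpha<1$, there is $F\subset B_{X^*}$ with $|F|\le(3/\alpha)^D$ and $\max_{f\in F}f(y)\ge(1-\alpha)\|y\|$ for all $y\in Y$.

## 2. Proof of Theorem A

**Proposition 2.1.** *Let $X$ be infinite-dimensional. For every finite-codimensional subspace $Z\subset X$, let a subspace $E_Z\subset Z$ be given, with $\sup_Z\dim E_Z<\infty$. Then some $E_Z$ is contained in a finite-dimensional subspace of $X$ having a basis with constant at most $200$.*

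*Proof.* **Step 1: a spreading norm.** Take an ultrafilter on the finite-codimensional subspaces that contains every set $\{Z:Z\subset Z_0\}$. We may assume that $\dim E_Z=d\ge1$ along it. Let $V=\mathbb R^d$, with Euclidean norm $|\cdot|$. Auerbach bases give isomorphisms $u_Z:V\to E_Z$ with $\|v\|_\infty\le\|u_Zv\|\le\|v\|_1$. Since $E_Z\subset Z$, we have $u_Zv\to0$ weakly for each $v$. Put
$$p(v_1,\dots,v_n)=\lim_{Z_1}\cdots\lim_{Z_n}\Big\|\sum_i u_{Z_i}v_i\Big\|.$$

Inserting or removing zero entries does not change $p$. Replacing an entry $v_i$ by zero does not increase $p$. Indeed, the function
$$w\mapsto\lim_{Z_{i+1}}\cdots\lim_{Z_n}\Big\|w+\sum_{j>i}u_{Z_j}v_j\Big\|$$
is convex and continuous, hence weakly lower semicontinuous. It follows that multiplying the entries by scalars of modulus at most $c$ multiplies $p$ by at most $2c$, and that
$$d^{-1/2}\max_i|v_i|\le p(v_1,\dots,v_n)\le d^{1/2}\sum_i|v_i|.\tag{1}$$

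**Step 2: weighted Haar coordinates.** Fix $M=2^L\ge(14d)^4$. Let $S$ be the space of functions $[0,1)\to V$ that are constant on dyadic intervals of length $1/M$.

For a dyadic interval $I$ of length $|I|>1/M$, let $\chi_I$ equal $1$ on its left half, $-1$ on its right half, and $0$ elsewhere. Add an index $*$, with $\chi_*=1$ and $|*|=1$. Order these $M$ indices by decreasing length, with $*$ first. For $g\in S$ put
$$c_I(g)=|I|^{-1/4}\int g\chi_I,\qquad p(g)=p\big((c_I(g))_I\big).$$
Thus $g=\sum_I|I|^{-3/4}c_I(g)\chi_I$. We claim that
$$p(1_{[0,s)}g)\le48\,p(g)\qquad(s=0,1/M,\dots,(M-1)/M).\tag{2}$$

In these coordinates, multiplication by $1_{[0,s)}$ has the scalar matrix
$$|J|^{-1/4}|I|^{-3/4}\int_0^s\chi_I\chi_J.$$
Consider the chain formed by $I_{-1}=*$ and the intervals $I_0\supset\dots\supset I_{L-1}$ containing $s$. The function $1_{[0,s)}$ is constant on every interval outside this chain. So, on the coordinates outside the chain, the matrix acts as a coordinate projection, and no entries link those coordinates to the chain.

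For $I=I_i$ and $J=I_j$, the entry has modulus at most
$$|J|^{-1/4}|I|^{-3/4}\min(|I|,|J|)\le2\cdot2^{-|i-j|/4}.$$
Each diagonal $j-i=r$ of this block deletes entries, multiplies the remaining ones by scalars, and moves them without changing their order. Step 1 therefore bounds the norm of the whole matrix by $1+4\sum_{r\in\mathbb Z}2^{-|r|/4}<48$. This proves (2).

For a dyadic interval $J$ of length $1/M$ and $v\in V$, (1) also gives
$$p(v1_J)\le\frac{\sqrt d\,|v|}{M}\Big(1+\sum_{l=0}^{L-1}2^{l/4}\Big)\le7\sqrt d\,M^{-3/4}|v|.\tag{3}$$

**Step 3: a Euclidean summand.** Define
$$|g|_H=d^{-1/2}\Big(\int|g|^2\Big)^{1/2},\qquad \|g\|_S=\max\Big\{p(g),\Big|g-\int g\Big|_H\Big\}.$$
By (1), $|g|_H\le2\|g\|_S$. Hence every value of $g$ has Euclidean norm at most $2\sqrt{Md}\,\|g\|_S$.

Order the basis $(e_i1_J)$ of $S$ first by $J$, from left to right, and then by $i$. A partial sum projection has the form $Pg=1_{[0,s)}g+v1_J$, where $v$ is a coordinate truncation of the value of $g$ on $J$. By (2) and (3),
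$$p(Pg)\le(48+14dM^{-1/4})\|g\|_S\le49\|g\|_S.$$
Also $|Pg-\int Pg|_H\le|Pg|_H\le|g|_H\le2\|g\|_S$. So this basis has constant at most $49$.

**Step 4: embedding $S$ in $X$.** Fix a small $\varepsilon>0$. Approximate the iterated limits on a finite net of $V^M$. This gives $Z_1,\dots,Z_M$ and a scalar multiple $U$ of the map $g\mapsto\sum_i u_{Z_i}c_i(g)$ such that
$$p(g)\le\|Ug\|\le(1+\varepsilon)p(g).$$
Here $c_i$ is the $i$th coordinate in the order of Step 2. The map $U$ sends the constant functions onto $E_{Z_1}$.

Take a finite set norming $U(S)$ within $1+\varepsilon$. By Dvoretzky's theorem, there is a linear map $W$ from $S$ into the annihilator of this set with $|g|_H\le\|Wg\|\le(1+\varepsilon)|g|_H$. Then $Rg=Ug+W(g-\int g)$ satisfies
$$(2+\varepsilon)^{-1}\|g\|_S\le\|Rg\|\le(2+2\varepsilon)\|g\|_S.$$
The space $R(S)$ contains $E_{Z_1}$. For small $\varepsilon$, it has a basis with constant at most $49(2+\varepsilon)(2+2\varepsilon)\le200$. ∎

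*Proof of Theorem A.* Take a weakly null sequence whose images under $T$ are bounded away from zero. It is uniformly integrable. Truncating, passing to a subsequence, subtracting the weak limit and rescaling gives a weakly null sequence $(r_t)$ with $|r_t|\le1$, functionals $f_t\in S_{X^*}$, and $\delta>0$ such that $f_t(Tr_t)\ge2\delta$.

We may assume that $r_tT^*f_t\to h$ weak-star in $L_\infty$. Then $A^0_1=\{h\ge2\delta\}$ has positive measure. The following is the splitting step of [GJ].

*Claim. Let $A_1,\dots,A_m\subset A^0_1$ have positive measure, and let $Z\subset X$ have finite codimension. There are $f\in S_{X^*}$ and functions $u_k$ with*
$$|u_k|=1_{A_k},\qquad\int u_k=0,\qquad Tu_k\in Z,\qquad f(Tu_k)>\delta\mu(A_k).$$

For $u\in L_\infty(A_k)$, the two middle conditions say that $u$ is orthogonal to a finite-dimensional space $F_k\subset L_\infty(A_k)$. Let $Q_k$ be the orthogonal projection onto $F_k$. Then $\|Q_kr_t\|_\infty\to0$, and
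$$w_{t,k}=\frac{r_t1_{A_k}-Q_kr_t}{1+\|Q_kr_t\|_\infty}\in C_k:=\{u:|u|\le1_{A_k},\ u\perp F_k\}.$$
Moreover $f_t(Tw_{t,k})\to\int_{A_k}h\ge2\delta\mu(A_k)$. Take $f=f_t$ with $t$ large, and let $u_k$ be an extreme point of the weak-star compact convex set $C_k$ that maximizes $T^*f$.

If $|u_k|\le1-\alpha$ on a subset of $A_k$ of positive measure, with $\alpha>0$, that subset supports a nonzero $w\perp F_k$ with $|w|\le\alpha$. Then $u_k\pm w\in C_k$, contradicting extremality. Hence $|u_k|=1_{A_k}$, and the claim follows.

Let $G_{-1}=\operatorname{span}\{Th_1\}$. Suppose the sets $A^n_k$ and the spaces $G_{-1},\dots,G_{n-1}$ have been chosen. Let $X_0$ be the annihilator of a finite subset of $S_{X^*}$ norming the sum of these spaces within $\tau_n$. It is infinite-dimensional, since $X$ fails the CCP.

For each finite-codimensional $Z\subset X_0$, the claim splits the sets $A^n_k$ and gives a space $E_Z=\operatorname{span}_k\{Tu_k\}\subset Z$ of dimension at most $2^n$. Proposition 2.1, applied in $X_0$, selects one $Z$ and a space $G_n\subset X_0$ containing $E_Z$. Use the splitting and the functional belonging to this $Z$. This establishes 1–4.

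Finally, choose $\prod\tau_n\le402/401$. By (F), the closed span $Y$ of the $G_n$ has a basis with constant at most $402$. The closed span of $(h_j)$ is isometric to $L_1$, and $T$ maps it into $Y$. The Rademacher functions $2^{-n}\sum_kh_{2^n+k}$ are weakly null, while their images have norm greater than $\delta$. Thus $Y$ fails the CCP. ∎

## 3. Theorem B: reduction to averages in trees

For the rest of the paper assume:

**(H)** *Every subspace of $X$ with a basis of constant at most $40$ has the RNP.*

We show that every operator $L_1\to X$ is representable. The method is to place a martingale along the branches of a random tree whose span has a basis. Convergence then reduces to convergence of averages over the tree. Section 6 produces averages with small scalar variances. Section 5 reduces those to martingales with concentrated increments, which are treated in Section 4.

Given positive integers $b_k$, put $\Gamma_k=\prod_{j=1}^k\{1,\dots,b_j\}$, with $\Gamma_0$ consisting of the root. Give the infinite branches the uniform product measure. Write $\sigma^-$ for the parent of a node $\sigma$, and $\sigma|k$ for its ancestor at level $k$.

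For an *array* $(x_\sigma)$ of vectors indexed by the nodes, put $d_\sigma=x_\sigma-x_{\sigma^-}$. For $k\ge|\sigma|$, let $\bar x^\sigma_k$ be the average of $x_\rho$ over the descendants $\rho\in\Gamma_k$ of $\sigma$.

Call the array *regular* if there are vectors $d'_\sigma$ such that
$$\sum_k\operatorname*{avg}_{\sigma\in\Gamma_k}\|d_\sigma-d'_\sigma\|<\infty$$
and the spaces $G_k=\operatorname{span}\{d'_\sigma:\sigma\in\Gamma_k\}$, from some index $k_0$ onward, satisfy the hypotheses of (F) with $K=18$.

Our filtrations will consist of finite $\sigma$-algebras. A *martingale array* is a random array that is a martingale along every branch, with respect to a common filtration $(\mathcal F_k)$, and satisfies $\sup_\sigma\mathbb E\|x_\sigma\|<\infty$. Each $(\bar x_k^\sigma)_k$ is then an $L_1$-bounded martingale.

**Lemma 3.1.** *Suppose a martingale array is almost surely regular and every $(\bar x^\sigma_k)_k$ converges almost surely. Then there is a fixed branch $\gamma$ such that $(x_{\gamma|k})_k$ converges almost surely.*

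*Proof.* The submartingale $\operatorname{avg}_{\Gamma_k}\|x_\sigma\|$ is almost surely bounded. Fix an outcome for which it is bounded, the array is regular, and all the averages converge. By Fubini's theorem, it suffices to prove convergence along almost every branch for this outcome.

Increase $k_0$ so that the product $\tau$ in (F) is at most $40/37$. Replace $x_\sigma$ by $\sum_{k_0\le k\le|\sigma|}d'_{\sigma|k}$. By the summability condition, this preserves the boundedness and the convergence of averages. It also does not affect convergence along almost every branch.

The array now lies in $Y=\overline{\sum_{k\ge k_0}G_k}$, which has the RNP by (H). The vectors $y_\sigma=\lim_k\bar x^\sigma_k$ form an $L_1$-bounded $Y$-valued martingale on the branch space. Hence $y_{\gamma|l}\to y_\gamma\in Y$ for almost every $\gamma$.

The FDD projections satisfy $P_ky_{\gamma|l}=x_{\gamma|k}$ for $l\ge k\ge k_0$. Therefore $x_{\gamma|k}=P_ky_\gamma\to y_\gamma$. ∎

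We will use *branching copies* of a martingale $(M_k,\mathcal G_k)$. Assign a random atom of $\mathcal G_0$ to the root, with its given law. Conditionally on all earlier levels, assign to each node of level $k$ an atom of $\mathcal G_k$, drawn from the conditional law inside its parent's atom. Let $x_\sigma$ be the value of $M_k$ on the assigned atom. Whatever the dependence within a level, this is a martingale array, and every branch has the law of $M$.

Call a quantity *elementary* if it is bounded by a fixed iterate of the exponential function of $k$. Elementary bounds are preserved by sums, products, powers, and products over $j\le k$. Put
$$N_0=2^{30},\qquad N_{j+1}=2^{\lfloor N_j^{1/3}\rfloor}.$$
Then $N_0\cdots N_j\le N_j^2$, and $N_{j+2}\ge e^{N_j}$ for large $j$. So for every elementary function $E$ there is $c$ such that $E(N_j)\le N_{j+c}$ for large $j$.

## 4. Martingales with concentrated increments

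Call a random vector *$n$-diffuse* if it has the law of a finite sum $\sum Z_l$ of independent, finitely valued, mean-zero vectors with
$$\sum_l\|Z_l\|_\infty\le2,\qquad\|Z_l\|_\infty\le2/n\quad\text{for all }l.$$
If $\xi_1,\dots,\xi_s$ are independent and $n$-diffuse, and the real function $H$ is $1$-Lipschitz in each variable, the bounded differences inequality [Mc] gives
$$\mathbb P\big(|H(\xi_1,\dots,\xi_s)-\mathbb EH|>\varepsilon s\big)\le2e^{-\varepsilon^2ns/8}.\tag{4}$$

**Lemma 4.1.** *Let $\xi_1,\dots,\xi_m$ be independent $n$-diffuse vectors with at most $P$ different laws. Let $0<\varepsilon<1/2$ and $J=2P\lceil1+2\varepsilon^{-1}\log(m/\varepsilon)\rceil$. Suppose $\varepsilon^2n\ge48J\log(Jm)$. With probability at least $1-4e^{-\varepsilon^2n/16}$, simultaneously for all $a\in\mathbb R^m$,*
$$\Big|\,\Big\|\sum a_i\xi_i\Big\|-\mathbb E\Big\|\sum a_i\xi_i\Big\|\,\Big|\le9\varepsilon\|a\|_1.$$

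*Proof.* Let $\|a\|_1=1$. Replace entries of modulus less than $\varepsilon/m$ by zero. Round the others toward zero to numbers $\pm(1+\varepsilon)^{-l}$, with $l\ge0$ an integer. This changes $a$ by at most $2\varepsilon$ in $\ell_1$, and the left side by at most $8\varepsilon$.

Group the support of the rounded vector by coefficient and law. We obtain sets $I_1,\dots,I_r$ with coefficients $\alpha_1,\dots,\alpha_r$, where $r\le J$. Order them so that $|I_1|\le\dots\le|I_r|$. Let $H_j$ be the conditional expectation of the norm of the rounded sum, given the vectors indexed by $I_1\cup\dots\cup I_j$. With $s=|I_j|$, (4) gives
$$\mathbb P\big(|H_j-H_{j-1}|>\varepsilon|\alpha_j|s\big)\le2e^{-\varepsilon^2ns/8}.$$

This event is specified by $j$ and $r$, the coefficients, laws and sizes of all groups, and the sets $I_1,\dots,I_j$. It does not depend on the locations of the later groups. For given $s$, there are therefore at most
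$$J^2(Jm)^Jm^{Js}\le(Jm)^{3Js}\le e^{\varepsilon^2ns/16}$$
such events. Their union, over all $s\ge1$, has probability at most $4e^{-\varepsilon^2n/16}$. Outside it, every rounded vector satisfies $|H_r-H_0|\le\varepsilon\sum_j|\alpha_j||I_j|\le\varepsilon$. ∎

**Proposition 4.2.** *Let $s,t\ge0$ be integers and let $(M_k,\mathcal G_k)$ be an $L_1$-bounded martingale in $X$. Suppose that, for all large $k$, the increment $M_k-M_{k-1}$*

* *takes values in a nonrandom subspace of dimension at most $N_{2k+t}$, and*
* *is $N_{2k+s}$-diffuse conditionally on each atom of $\mathcal G_{k-1}$.*

*Then $M$ converges almost surely.*

*Proof.* If an $n$-diffuse vector takes values in a $D$-dimensional subspace, so do its independent mean-zero summands. John's theorem then bounds its expected norm by $2\sqrt{D/n}$. For $s>t$ this gives $\sum_k\mathbb E\|M_k-M_{k-1}\|<\infty$. We fix $t$ and proceed by downward induction on $s$.

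**The tree.** Take $b_k=1$ for the finitely many exceptional $k$, and $b_k=N_{2k+s+1}$ thereafter. At a large level $k$, write
$$n=N_{2k+s},\quad b=b_k,\quad P=|\Gamma_{k-1}|,\quad\theta=2^{-k},\quad\varepsilon=\theta^2/P.$$
Since $P\le N_{2k+s-1}^2$, the quantities $P$, $2^k$ and $1/\varepsilon$ are bounded by a fixed power of $\log n$. Also $b$ is a power of two and $\log b\le n^{1/3}$.

Condition on the earlier levels. For each parent $p\in\Gamma_{k-1}$, draw $b$ atoms from its conditional law, with all $Pb$ draws independent. Denote the resulting increments by $\xi_{p,i}$, and put
$$\psi_p(l)=\mathbb E\Big\|\frac1l\sum_{i\le l}\xi_{p,i}\Big\|.$$
If $\psi_p(b)>\theta$, call $p$ *full* and put $l_p=b$. Otherwise let $l_p$ be the least power of two with $\psi_p(l_p)\le\theta$. Give the children of $p$ the first $l_p$ sampled atoms, each repeated $b/l_p$ times. This defines branching copies of $M$.

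**Regularity.** Put $d'_\rho=0$ if $l_{\rho^-}=1$, and $d'_\rho=d_\rho$ otherwise. Then $\mathbb E\|d_\rho-d'_\rho\|\le\theta$, so the summability condition holds almost surely.

If $l_p>1$, then $\psi_p(l_p)>\theta/2$, because $\psi_p(2l)\ge\psi_p(l)/2$ by Jensen's inequality. For coefficients $a_{p,i}$ with $l_p>1$ and $i\le l_p$, put
$$z=\sum a_{p,i}\xi_{p,i},\qquad e(a)=\mathbb E\|z\|.$$
Deleting coefficients does not increase $e$. Keep only one parent and one sign, chosen to carry at least $\|a\|_1/(2P)$ of the mass. Averaging over permutations of that parent's $l_p$ samples gives $e(a)\ge\theta\|a\|_1/(4P)$, that is,
$$\varepsilon\|a\|_1\le4\theta e(a).\tag{5}$$

Lemma 4.1 applies with $m=Pb$ for large $k$, since $J\log(Jm)\le n^{2/3}(\log n)^{O(1)}$. Outside an event of summable probability,
$$\big|\|z\|-e(a)\big|\le36\theta e(a)\qquad\text{for all }a.\tag{6}$$
By (5) and (6), the retained samples form a basis of $G_k$ with constant at most $(1+36\theta)/(1-36\theta)\le18$, for large $k$.

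The earlier differences span a space of dimension at most $kP$. Choose $F$ for this space by (N), with $\alpha=\theta$. By (4), all the inequalities $|f(\xi_{p,i})|\le\varepsilon$, for $f\in F$, hold outside an event of probability at most
$$2Pb(3/\theta)^{kP}e^{-\varepsilon^2n/8}.$$
This is also summable in $k$. Outside both exceptional events, (5) and (6) give $|f(z)|\le8\theta\|z\|$ for $z\in G_k$ and large $k$. Fact (M) now gives $\tau_k=1+O(2^{-k})$. By Borel–Cantelli, the array is almost surely regular.

**The averages.** Fix $\sigma$. For large $k$, split $\bar x^\sigma_k-\bar x^\sigma_{k-1}$ into the contributions of the full parents and of the other parents. Both are martingale differences, since fullness is determined at level $k-1$.

The second contribution has expected norm at most $2^{-k}$. Its series therefore converges almost surely and in $L_1$, and the first contributions are the increments of an $L_1$-bounded martingale.

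Conditionally on the past, the first contribution is a sum of at most $1/w$ independent mean-zero vectors $wd_\rho$, where $w\le1/b_k$ and $\|d_\rho\|\le2$. It is thus $N_{2k+s+1}$-diffuse. It lies in the same nonrandom subspace as $M_k-M_{k-1}$. The induction hypothesis shows that $\bar x^\sigma_k$ converges almost surely. Lemma 3.1 finishes the proof. ∎

## 5. Martingales with small scalar variances

**Proposition 5.1.** *Let $(M_k,\mathcal G_k)$ be a martingale in $B_X$. Suppose that the number of atoms of $\mathcal G_k$ is elementary and that*
$$\mathbb E\big[f(M_k-M_{k-1})^2\mid\mathcal G_{k-1}\big]\le2^{-k}\qquad(f\in B_{X^*},\ k\ge1).$$
*Then $M$ converges almost surely.*

*Proof.* Put $t_k=N_{2k+6}$ and $b_k=N_{2k}$. Form branching copies of $(M_{t_k})_k$, with conditionally independent choices within each level. Enumerate the differences level by level as $d_1,d_2,\dots$.

If $d_i$ belongs to level $k$, then $i\le kN_{2k}^2$, so $t_{k-1}\ge i^3$ for large $k$. Conditionally on all earlier choices, orthogonality of martingale differences gives
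$$\mathbb Ef(d_i)^2\le2^{-t_{k-1}}\le2^{-i^3}\qquad(f\in B_{X^*}).$$
Choose $F_i$ by (N) for $\operatorname{span}\{d_j:j<i\}$, with $\alpha=2^{-i}$. Then
$$\mathbb P\Big(\max_{f\in F_i}|f(d_i)|>4^{-i}\Big)\le(3\cdot2^i)^i16^i2^{-i^3},$$
which is summable.

Replace $d_i$ by zero when $\|d_i\|\le2^{-i}$. Almost surely, (M) applies with $\alpha=2^{-i}$ to every sufficiently late retained vector $z=d_i$ and every $y$ in the span of its predecessors. The resulting constants have a convergent product. So the array is almost surely regular.

For each $\sigma$, the $k$th increment of $\bar x^\sigma$ is conditionally $N_{2k}$-diffuse. It lies in the span of the values of $M_{t_k}-M_{t_{k-1}}$. By the elementary bound, this span has dimension at most $N_{2k+t}$ for some fixed $t$ and all large $k$.

Proposition 4.2 and Lemma 3.1 show that $(M_{t_k})$ converges almost surely, hence in $L_1$. Therefore $M$ converges almost surely. ∎

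## 6. Arbitrary operators

Fix $T:L_1\to X$ with $\|T\|\le1$. For each $f\in B_{X^*}$, fix a Borel representative $\hat f:[0,1)\to[-1,1]$ of $T^*f$.

A *box* is a product $A=A_1\times\dots\times A_m$ of Borel sets of positive measure, equipped with normalized product measure. Put
$$x_i(A)=\frac{T1_{A_i}}{\mu(A_i)},\qquad
\xi^f_{A,a}(\omega)=\sum_i a_i\big(\hat f(\omega_i)-f(x_i(A))\big).$$
The summands are independent and have mean zero. If $\|a\|_1\le1$, then $|\xi^f_{A,a}|\le2$.

A *partition* means a finite partition into boxes, up to null sets. Write $\mathcal P(\omega)$ for the member containing $\omega$. Then
$$f\big(x_i(\mathcal P(\omega))\big)=\mathbb E[\hat f(\omega_i)\mid\mathcal P].\tag{7}$$
To *reveal $f$ to accuracy $\eta\le1$* on a box is to cut it into at most $(3/\eta)^m$ boxes on each of which every function $\hat f(\omega_i)$ oscillates by at most $\eta$.

At stage $k\ge1$ we use the following parameters. Put $m=2^k$ and $\varepsilon=100^{-k}$. Let $\mathcal A$ consist of the vectors in $B_{\ell_1^m}$ whose coordinates are nonzero integer multiples of $\varepsilon/(2m)$. This is an $\varepsilon$-net: multiply a vector by $1-\varepsilon/2$ and round its coordinates away from zero to nonzero multiples. Put
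$$q=4^k|\mathcal A|,\qquad r(A,a)=\sup_{f\in B_{X^*}}\|\xi^f_{A,a}\|_{L_q(A)}.$$
The numbers $|\mathcal A|$ and $q$ are elementary. All elementary bounds below depend only on $k$.

The first lemma prepares boxes on which a short list of functionals detects $r$ with high probability.

**Lemma 6.1.** *There are an elementary integer $S_k$ and a class of boxes of dimension $m/2$, called $k$-ready, with the following properties.*

*(a) Every box of dimension $m/2$ has a partition with at most $S_k$ members whose $k$-ready members have total probability at least $1-1/q$.*

*(b) Let $A'$ be $k$-ready, $A=A'\times A'$ and $a\in\mathcal A$. There are at most $S_k$ functions $g_t:A\to B_{X^*}$, constant on the members of a partition of size at most $S_k$, such that with probability at least $1-2/q$,*
$$r(A,a)\le8\max_t\big|\xi_{A,a}^{g_t(\omega)}(\omega)\big|+12\varepsilon.$$

*Proof.* Let $\mathcal H$ be the set of first and second halves of vectors in $\mathcal A$, and put $D=(3/\varepsilon)^{m|\mathcal H|}$. For each box $Q$ of dimension $m/2$ and each $c\in\mathcal H$, fix $f_{Q,c}$ attaining $r(Q,c)$ to within $\varepsilon$. Fix a partition of $Q$, with at most $D$ members, that reveals all these functionals to accuracy $\varepsilon$.

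Iterating this rule and following a random point gives a Markov chain of boxes $Q=Q_0\supset Q_1\supset\cdots$. The *type* of $Q$ is $(\lfloor r(Q,c)/\varepsilon\rfloor)_{c\in\mathcal H}$. There are at most $D$ types. Put
$$p=(\varepsilon/8)^q,\qquad L=\lceil q/p\rceil,\qquad t_*=DLq^2,\qquad S_k=D^{t_*}.$$
Call $Q$ *$k$-ready* if, with probability at least $1-1/q$, at least $L$ of the boxes $Q_0,\dots,Q_{t_*-1}$ have the type of $Q$.

(a) Call a time $t<t_*$ *bad* if the type of $Q_t$ occurs fewer than $L$ times during $[t,t+t_*)$. A bad time is among the last $L$ occurrences of its type during $[0,t_*)$. Thus each trajectory has at most $DL$ bad times, and some fixed $t<t_*$ is bad with probability at most $q^{-2}$.

By the Markov property, that probability is at least $q^{-1}\mathbb P(Q_t\text{ is not }k\text{-ready})$. The possible values of $Q_t$ form the required partition.

(b) Write $a=(a^0,a^1)$ and $\omega=(\omega^0,\omega^1)$. By symmetry, assume $\rho:=r(A',a^0)\ge r(A',a^1)$. Then $r(A,a)\le2\rho$. Put $\lambda=\rho-2\varepsilon$. If $\lambda<\varepsilon$, there is nothing to prove.

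Otherwise run the chain from $A'$ using $\omega^0$, and let $g_t=f_{Q_t,a^0}$ for $t<t_*$. Fix $\omega^1$. On $Q_t$, the function
$$\zeta_t=\xi_{A,a}^{g_t}(\cdot,\omega^1)$$
differs by a constant from the mean-zero function $\xi_{Q_t,a^0}^{g_t}$. If $Q_t$ has the type of $A'$, it follows that $\|\zeta_t\|_{L_q(Q_t)}\ge\lambda/2$. Since $|\zeta_t|\le2$,
$$\mathbb P(|\zeta_t|>\lambda/4\mid Q_t)\ge2^{-q}\big((\lambda/2)^q-(\lambda/4)^q\big)\ge p.$$

Call $t$ a success if $|\zeta_t|\ge\lambda/4-\varepsilon$ throughout $Q_{t+1}$. This is determined by the chain up to time $t+1$. Since $g_t$ is revealed at that time, each visit to the type of $A'$ is a success with conditional probability at least $p$.

The probability of no success before $t_*$ is therefore at most $1/q+(1-p)^L\le2/q$. A success gives $8|\zeta_t|\ge2\rho-12\varepsilon$. Integrate over $\omega^1$. ∎

The next lemma constructs one level of the tree.

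**Lemma 6.2.** *Let $A'$ be a box of dimension $m/2$, let $A=A'\times A'$, and let $Y\subset X$ have dimension at most $m$. There is a partition $\mathcal P$ of $A$ of elementary size, each member lying in a dyadic cube of side $2^{-k}$, with the following properties. Write*
$$d_i=x_i(\mathcal P(\omega))-x_i(A),\qquad d(a)=\sum_i a_id_i.$$
*Outside an event of probability $O(2^{-k})$, with an absolute implied constant:*

*(i) The box $\mathcal P(\omega)$ is $(k+1)$-ready.*

*(ii) If $A'$ is $k$-ready, then for all $a\in\mathbb R^m$ and $j\le m$,*
$$\Big\|\sum_{i\le j}a_id_i\Big\|\le17\|d(a)\|+80\varepsilon\|a\|_1.$$

*(iii) There is a finite set $F\subset B_{X^*}$, depending only on $\mathcal P(\omega)$, such that*
$$\max_{f\in F}f(y+d(a))\ge\|y+d(a)\|-6\varepsilon\qquad(y\in B_Y,\ \|a\|_1\le1),$$
$$\sum_{f\in F}\sum_{i\le m}\operatorname{Var}_{\mathcal P(\omega)_i}(\hat f)\le2^{-k}\varepsilon^2.$$

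*Proof.* **Choice of the partition.** Let $\mathcal Y$ be an $\varepsilon$-net of $B_Y$ of elementary size, containing $0$. Let $a^{[j]}$ denote $a$ with all coordinates after the $j$th replaced by zero. Put
$$\mathcal V=\{(y,a^{[j]}):y\in\mathcal Y,\ a\in\mathcal A,\ 1\le j\le m\}.$$
For $v=(y,a)\in\mathcal V$ and a partition $\mathcal Q$ of $A$, define
$$v_{\mathcal Q}=y+\sum_i a_i\big(x_i(\mathcal Q(\omega))-x_i(A)\big),\qquad
\Phi(\mathcal Q)=\sum_{v\in\mathcal V}\mathbb E\|v_{\mathcal Q}\|^2.$$
By (7) and Jensen's inequality, each summand of $\Phi$ is nondecreasing under refinement. Also $0\le\Phi\le9|\mathcal V|$. Let $\Phi^*(n)$ be the supremum of $\Phi$ over partitions with at most $n$ members. Put
$$\eta=\frac{4^{-k}\varepsilon^4}{32qm^2|\mathcal V|},\qquad\ell=q+S_k,\qquad R=3(\ell+1),$$
$$n_0=\lceil(3/\eta)^m\rceil\,2^{km}S_kS_{k+1}.$$

Among the numbers $n=n_0^{R^j}$ with $0\le j\le9|\mathcal V|/\eta$, one satisfies $\Phi^*(n^R)\le\Phi^*(n)+\eta$. This $n$ is elementary.

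Choose a partition with at most $n$ members and $\Phi\ge\Phi^*(n)-\eta$. Cut it by the dyadic cubes of side $2^{-k}$, and apply Lemma 6.1(a), at stage $k+1$, to each piece. The resulting partition $\mathcal P$ has at most $n^2$ members and satisfies (i) with the required probability. Moreover, every refinement $\mathcal Q$ of $\mathcal P$ with at most $n^R$ members satisfies
$$\mathbb E\|v_{\mathcal Q}\|^2\le\mathbb E\|v_{\mathcal P}\|^2+2\eta\qquad(v\in\mathcal V).\tag{8}$$

**A consequence of (8).** Call $g:A\to B_{X^*}$ *admissible* if it is constant on the members of some partition of size at most $n^2$. For $v=(y,a)\in\mathcal V$, put
$$v^g(\omega)=g(\omega)(y)+\xi_{A,a}^{g(\omega)}(\omega).$$
Choose a $\mathcal P$-measurable $f_v:A\to B_{X^*}$ with $f_v(v_{\mathcal P})=\|v_{\mathcal P}\|$. Given at most $\ell$ admissible functions $g_l$, put
$$W=\max\big\{|v^{f_v}|,\ \max_l|v^{g_l}|\big\}.$$

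Take the common refinement of $\mathcal P$ and the partitions of the $g_l$. On each piece, reveal the values of $f_v$ and of all the $g_l$ to accuracy $\eta$. This gives a partition $\mathcal Q$ with at most $n^{3(\ell+1)}=n^R$ members, for which $W\le\|v_{\mathcal Q}\|+\eta$. Both $W$ and $\|v_{\mathcal Q}\|$ are at most $3$, so (8) gives
$$\mathbb EW^2\le\mathbb E\|v_{\mathcal P}\|^2+8\eta.$$
On the other hand, $\mathbb E[W\mid\mathcal P]\ge\mathbb E[v^{f_v}\mid\mathcal P]=\|v_{\mathcal P}\|$. Expanding the squares yields
$$\mathbb E\big(W-\|v_{\mathcal P}\|\big)^2\le8\eta,\qquad
\mathbb E\big(v^{f_v}-\|v_{\mathcal P}\|\big)^2\le8\eta.\tag{9}$$
In particular, each of the inequalities
$$\max_l|v^{g_l}|\le\|v_{\mathcal P}\|+\varepsilon,\qquad
\|v_{\mathcal P}\|\le v^{f_v}+\varepsilon\tag{10}$$
fails with probability at most $8\eta/\varepsilon^2\le1/q$.

**Proof of (iii).** Take $F=\{f_v(\omega):v\in\mathcal Y\times\mathcal A\}$. Since $\|d_i\|\le2$, the nets approximate $y+d(a)$ to within $3\varepsilon$. This gives the first assertion.

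The coordinates are independent on each member of $\mathcal P$. For $v=(y,a)\in\mathcal Y\times\mathcal A$, the second estimate in (9) therefore says
$$\mathbb E\sum_i a_i^2\operatorname{Var}_{\mathcal P(\omega)_i}\big(\widehat{f_v(\omega)}\big)\le8\eta.$$
As $|a_i|\ge\varepsilon/(2m)$, the double sum in (iii) has expectation at most
$$8\eta|\mathcal V|(2m/\varepsilon)^2\le4^{-k}\varepsilon^2.$$
Markov's inequality proves the second assertion.

**Proof of (ii).** Assume $A'$ is $k$-ready. Fix $a\in\mathcal A$ and $1\le j<m$. Put $u=(0,a^{[j]})$, $v=(0,a)$ and $r=r(A,a)$. The functions in Lemma 6.1(b) are admissible. By that lemma and (10),
$$r\le8\|d(a)\|+20\varepsilon\tag{11}$$
outside an event of probability at most $3/q$.

Write $\omega=(\alpha,\beta)$, where $\alpha$ consists of the first $j$ coordinates. Let $\beta_1,\dots,\beta_q$ be copies of $\beta$, independent of each other and of $\omega$. Define
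$$g_l(\omega)=f_u(\alpha,\beta_l).$$
We use three observations.

* For almost every fixed choice of the $\beta_l$, each $g_l$ is admissible, because sections of boxes are boxes. Thus (10) applies to these functions.
* For a fixed functional $f$, the quantity $u^f$ depends only on $\alpha$. Given $\alpha$, the variables $u^{f_u},u^{g_1},\dots,u^{g_q}$ are therefore independent and identically distributed. Hence $u^{f_u}\le\max_lu^{g_l}$ except with probability at most $1/(q+1)$.
* Given $\alpha$ and the $\beta_l$, the functional $g_l$ is fixed and $v^{g_l}-u^{g_l}=\xi^{g_l}_{A,a-a^{[j]}}$. By Jensen's inequality, this has $L_q$-norm in $\beta$ at most $r$. Hence $\max_l|v^{g_l}-u^{g_l}|\le2r$ except with probability at most $q2^{-q}\le2/q$.

Together with (10), these give, outside an event of probability $O(1/q)$,
$$\|d(a^{[j]})\|\le u^{f_u}+\varepsilon
\le\max_l|v^{g_l}|+2r+\varepsilon
\le\|d(a)\|+2r+2\varepsilon.$$
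By (11),
$$\|d(a^{[j]})\|\le17\|d(a)\|+42\varepsilon.$$
This inequality no longer involves the auxiliary points $\beta_l$. Since $m|\mathcal A|/q=2^{-k}$, it holds for all $a\in\mathcal A$ and all $j$ outside an event of probability $O(2^{-k})$. Passing from the net to $B_{\ell_1^m}$ costs at most $36\varepsilon$. This proves (ii). ∎

### Proof of Theorem B

**The tree.** Start with $A^0=[0,1)$. At stage $k$, apply Lemma 6.2 with $A'=A^{k-1}$ and with $Y$ equal to the span of all earlier differences. There are fewer than $2^k$ of these. Let $A^k$ be a random member of the resulting partition, chosen according to its probability in $A^{k-1}\times A^{k-1}$.

Index the factors of $A^k$ by $\Gamma_k=\{1,2\}^k$, so that the two copies of a coordinate become its children. Write $A_\sigma$ for the factor indexed by $\sigma$, and put
$$u_\sigma=1_{A_\sigma}/\mu(A_\sigma),\qquad x_\sigma=Tu_\sigma.$$

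Let $\mathcal F_k$ record the first $k$ stages. It has an elementary number of atoms. We have $\mathbb E[u_\rho\mid\mathcal F_{k-1}]=u_{\rho^-}$ for $\rho\in\Gamma_k$, so $(x_\sigma)$ is a martingale array in $B_X$. By (7), Jensen's inequality and independence of coordinates,
$$\mathbb E\Big[f\Big(\sum_{\rho\in\Gamma_k}a_\rho d_\rho\Big)^2\Bigm|\mathcal F_{k-1}\Big]
\le\sum_{\rho\in\Gamma_k}a_\rho^2\operatorname{Var}_{A_{\rho^-}}(\hat f).\tag{12}$$

**Regularity.** By Borel–Cantelli, almost surely (i)–(iii) hold at all large stages, and the box entering each of these stages is ready. Let $F_k$ be the set in (iii), or the empty set if (iii) fails. Chebyshev's inequality and (12) show that
$$|f(d_\rho)|\le100^{-k}\qquad(f\in F_k,\ \rho\in\Gamma_{k+1})\tag{13}$$
fails with probability at most $2\cdot2^{-k}$. So (13) also holds for all large $k$, almost surely. Fix such an outcome.

At level $k$, replace differences of norm at most $2^{-k}$ by zero, and let $G_k$ be the span of the others. The summability condition holds. For $a$ supported on the retained indices, subtracting consecutive partial sums in (ii) gives
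$$4^{-k}\|a\|_1\le2^{-k}\|a\|_\infty\le34\|d(a)\|+160\cdot100^{-k}\|a\|_1.$$
Thus, for large $k$,
$$\|a\|_1\le35\cdot4^k\|d(a)\|.\tag{14}$$
Substituting (14) into (ii), the retained vectors form a basis of $G_k$ with constant at most $18$, for large $k$.

Fix a large $k_0$, and let $Y_k=G_{k_0}+\dots+G_k$, with $Y_{k_0-1}=\{0\}$. Suppose inductively that $\|y\|\le2\|y+z\|$ for $y\in Y_{k-1}$ and $z\in G_k$. This is trivial for $k=k_0$.

Every unit vector $w\in Y_k$ can then be written as $y+d(a)$, with $y\in Y_{k-1}$, $\|y\|\le2$ and $\|a\|_1\le105\cdot4^k$. Rescaling and using (iii), we find $f\in F_k$ with
$$f(w)\ge1-630\cdot25^{-k}.$$
By (13) and (14), the same $f$ satisfies $|f(z)|\le140\cdot25^{-k}\|z\|$ for $z\in G_{k+1}$. Fact (M) gives
$$\|w\|\le\big(1+O(25^{-k})\big)\|w+z\|\qquad(w\in Y_k,\ z\in G_{k+1}).$$
For large $k_0$ this continues the induction. The constants have a convergent product, so the array is regular.

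**The averages.** Fix $\sigma$ and put $M_j=\bar x^\sigma_{|\sigma|+j}$. Its $j$th increment is an average of $2^j$ differences. By (12), each $f\in B_{X^*}$ applied to that increment has conditional second moment at most $2^{-j}$. Proposition 5.1 shows that $M$ converges almost surely.

By Lemma 3.1, there is a fixed branch $\gamma$ along which $x_{\gamma|k}$ converges almost surely, say to $x_\infty$.

**Representability.** Let $I_k$ be the random dyadic interval of length $2^{-k}$ containing $A_{\gamma|k}$. For a fixed dyadic interval $I$ of that length and $l\ge k$,
$$1_{\{I_k=I\}}\,u_{\gamma|l}=1_I\,u_{\gamma|l}$$
as elements of $L_1$. Since $\mathbb Eu_{\gamma|l}=1$, the expectation of either side is $1_I$. Integrating over $[0,1)$ gives $\mathbb P(I_k=I)=\mu(I)$. Applying $T$ and letting $l\to\infty$ gives
$$T1_I=\mathbb E\big[1_{\{I_k=I\}}x_\infty\big].$$

The random point $\zeta\in\bigcap_k\overline{I_k}$ is uniformly distributed. The bounded Bochner measurable function $\varphi(s)=\mathbb E[x_\infty\mid\zeta=s]$ satisfies $T1_I=\int_I\varphi\,d\mu$ for every dyadic interval $I$. Hence $T$ is representable.

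Since $T$ was arbitrary, (H) implies that $X$ has the RNP. ∎
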